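# The Serre problem with bounded fibers

Claude

*Autonomous unpublished manuscript*

**Abstract.** A bundle over a Stein manifold whose fiber is a bounded pseudoconvex domain with finite first Betti number is Stein whenever the torus bundle defined by the first cohomology of the fiber is Stein. This fails for Kobayashi hyperbolic fibers, even simply connected ones.

---

The subject of this paper is Serre's question whether a holomorphic fiber bundle $E\to B$ is Stein when its base and its fiber are. As in [Pfl-Zwo], $\mathfrak S$ denotes the class of fibers for which the answer is always yes. All bases are connected manifolds.

We are mainly concerned with fibers that are bounded pseudoconvex domains $D\subset\mathbb C^n$. Siu proved that $D\in\mathfrak S$ if the first Betti number $b_1(D)$ vanishes (see [Siu]). Cœuré and Loeb found a bounded Reinhardt domain in $\mathbb C^2$, with $b_1=2$, outside $\mathfrak S$ (see [Coe-Loeb]). Pflug and Zwonek then determined all hyperbolic pseudoconvex Reinhardt domains in $\mathbb C^2$ outside $\mathfrak S$. Each of them has a monomial automorphism whose matrix has an eigenvalue $\lambda>1$. They asked what happens in higher dimension, and the same role of eigenvalues was found for further Reinhardt domains in [Oel-Zaf] and [Zaf 2]. These classifications rest on the torus action.

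We show that the positive half of this picture needs no symmetry. The matrix of a monomial automorphism describes its action on $H^1(D,\mathbb Z)$, and this action exists for every domain.

A bundle with a bounded fiber $D$ is flat (see [Roy]). Thus $E=(\tilde B\times D)/\Gamma$, where $\Gamma=\pi_1(B)$ acts on the universal covering $\tilde B$ and, through the monodromy, on $D$. If $b_1(D)<\infty$, then $L:=H^1(D,\mathbb Z)$ is free abelian of finite rank. The group $\Gamma$ acts on the torus $T:=\operatorname{Hom}(L,\mathbb C_*)$ by the monomial maps $(\gamma t)(\alpha):=t(\gamma^*\alpha)$. We put
$$E_T:=(\tilde B\times T)/\Gamma .$$
This bundle has a Reinhardt fiber and depends only on $B$ and the matrices $\gamma^*$. Our main result is the following.

**Theorem 1.** *Let $D\subset\mathbb C^n$ be a bounded pseudoconvex domain with $b_1(D)<\infty$, and let $E$ be a holomorphic bundle with fiber $D$ over a Stein manifold. If $E_T$ is Stein, then $E$ is Stein.*

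So every counterexample with such a fiber comes with a Reinhardt counterexample over the same base.

**Corollary 2.** *Let $E$ be a holomorphic bundle over a Stein manifold $B$ whose fiber is a bounded pseudoconvex domain $D\subset\mathbb C^n$. Then $E$ is Stein in each of the following cases:*

*(a) $b_1(D)<\infty$, and all eigenvalues of all monodromy maps on $H^1(D,\mathbb Z)$ have modulus one;*

*(b) $b_1(D)\le1$;*

*(c) $b_1(D)<\infty$, $B=\{1<|\zeta|<e^m\}$ and $m\log r\le2\pi^2$, where $r$ is the larger of the spectral radii of the monodromy and of its inverse on $H^1(D,\mathbb Z)$;*

*(d) the monodromy acts trivially on $H^1(D,\mathbb Z)$, with no restriction on $b_1(D)$.*

*In particular, if $b_1(D)<\infty$ and $D\notin\mathfrak S$, then some automorphism of $D$ has an eigenvalue of modulus greater than one on $H^1(D,\mathbb Z)$.*

Part (b) extends Siu's theorem, and the Cœuré–Loeb domain shows that the bound cannot be raised. It covers all hyperbolic pseudoconvex Reinhardt domains in $\mathbb C^2$ that meet an axis, while (a) covers the parabolic domains of [Pfl-Zwo]. The constant in (c) is also optimal: for Reinhardt domains in $\mathbb C_*^n$ with monomial monodromy, Zaffran proved that this inequality is necessary and sufficient (see [Zaf 2]). The other classical positive results, such as those of [Hir], [Ste] and [Mok], assume a completeness or convexity property of the fiber, or that it has dimension one.

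For pseudoconvex Reinhardt domains, hyperbolicity and boundedness agree up to biholomorphism. In general they behave differently, and even Siu's theorem fails for hyperbolic fibers.

**Theorem 3.** *There is a simply connected Kobayashi hyperbolic Stein surface $F\notin\mathfrak S$. It is the fiber of a non-Stein bundle over $\mathbb C_*$.*

The proof of Theorem 1 starts from Siu's idea of working with logarithms of Jacobians. They grow at most exponentially along $\Gamma$, so they can be averaged with holomorphic coefficients. When $b_1(D)>0$ they are multivalued. We shall split off their periods in a way that is equivariant and holomorphic in the base. What remains is governed by a vector in $L$, and the Steinness of $E_T$ supplies a weight that compensates for it.

We use the following standard facts without further comment.

- A manifold with a continuous strictly plurisubharmonic exhaustion function is Stein.
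- If $\tau$ is continuous and plurisubharmonic on $X$, then $X$ is Stein if and only if all sets $\{\tau<c\}$ are Stein. (These sets form Runge pairs.)
- Coverings of a Stein manifold and principal $\mathbb C_*$-bundles over it are Stein. A manifold with a finite Stein covering is Stein.

Two further results are needed.

**Theorem 4** (see [Che-Yau], [Mok-Yau]). *A bounded pseudoconvex domain $D\subset\mathbb C^n$ has a unique complete Kähler–Einstein metric with a given negative Einstein constant. If $e^\varphi$ is the density of its volume form, then $\varphi$ is a smooth strictly plurisubharmonic exhaustion function on $D$.*

**Theorem 5** (see [Kis]). *Let $\Omega\subset\mathbb C^d\times\mathbb C^N$ be pseudoconvex and invariant under imaginary translations of the second variable, with connected fibers over $\mathbb C^d$. If $u(b,\zeta)$ is plurisubharmonic on $\Omega$ and independent of $\operatorname{Im}\zeta$, then $\inf_\zeta u(b,\zeta)$ is plurisubharmonic (possibly $-\infty$) on the projection of $\Omega$.*

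For $\gamma\in\Gamma$ let $J_\gamma$ be the Jacobian of the corresponding automorphism of $D$, and put
$$h_\gamma:=\log|J_\gamma|^2,\qquad \theta_\gamma:=\partial h_\gamma=\frac{dJ_\gamma}{J_\gamma},\qquad j(\gamma):=\frac{[\theta_\gamma]}{2\pi i}\in H^1(D,\mathbb Z).$$
The uniqueness in Theorem 4 and the chain rule give
$$\varphi\circ\gamma+h_\gamma=\varphi,\tag{1}$$
$$h_{\gamma\delta}=h_\gamma\circ\delta+h_\delta,\qquad\theta_{\gamma\delta}=\delta^*\theta_\gamma+\theta_\delta,\qquad j(\gamma\delta)=\delta^*j(\gamma)+j(\delta).\tag{2}$$

Until the end of the proof of Theorem 1, $L$ may be *any* finitely generated $\Gamma$-invariant subgroup of $H^1(D,\mathbb Z)$ containing all $j(\gamma)$, with $T$ and $E_T$ formed from it.

Fix $z_0\in D$. Embed $B$ as a closed submanifold of a Euclidean space and put $\omega:=i\partial\bar\partial|b|^2$. Functions and forms on $B$ are also regarded as defined on $\tilde B$. For $U\subset B$, its full preimage in $\tilde B$ is denoted by $\tilde U$. Fix a smooth function $\vartheta\ge0$ on $\tilde B$ such that
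$$\sum_{\gamma\in\Gamma}\vartheta(\gamma^{-1}b)=1,\qquad b\in\tilde B,$$
with only finitely many nonzero terms on each compact set.

In the next two lemmas $\Gamma$ is finitely generated, and $|\gamma|$ is the word length with respect to a finite symmetric set of generators.

**Lemma 6.** *There is an $A_0$ such that for every compact $K\subset D$*
$$\sup_K|\theta_\gamma|\le C_Ke^{A_0|\gamma|},\qquad\gamma\in\Gamma .$$

*Proof of Lemma 6.* By (1), the harmonic functions $h_\gamma$ are bounded above by $\varphi-\min\varphi$. Harnack's inequality and the gradient estimate for harmonic functions give
$$\sup_K\,(|h_\gamma|+|\theta_\gamma|)\le C_K(1+|h_\gamma(z_0)|).$$
For a generator $s$ we have $h_{\gamma s}(z_0)=h_\gamma(sz_0)+h_s(z_0)$. Hence $1+|h_{\gamma s}(z_0)|\le C(1+|h_\gamma(z_0)|)$, with $C$ independent of $\gamma$ and $s$. Induction on $|\gamma|$ finishes the proof. ∎

Next we construct holomorphic partitions of unity. Weighted extension from a fiber of a covering is a known technique (see [Nap], [Lár], [Bru]). We give the argument in the form we need.

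**Lemma 7.** *Let $U'\Subset B$ be a Stein open set, let $Q_0\subset\tilde U'$ be compact, and let $A$ be so large that $\sum_\gamma e^{-A|\gamma|}<\infty$. Then there are functions $\chi_a\in\mathcal O(\tilde U')$, $a\in Q_0$, such that*
$$\sum_\gamma\chi_a(\gamma b)=1\ \text{ on }\tilde U',\qquad\chi_a(a)=1,\qquad\chi_a(\gamma a)=0\ \text{ for }\gamma\ne1,\tag{3}$$
*and for every compact $Q\subset\tilde U'$*
$$|\chi_a(\gamma b)|\le C_Qe^{-A|\gamma|},\qquad a\in Q_0,\ b\in Q,\ \gamma\in\Gamma.\tag{4}$$

*Proof of Lemma 7.* Take a Stein open set $U''$ with $U'\Subset U''\Subset B$. Take a compact set $Q_1\subset\tilde U''$ that contains $Q_0$ and projects onto $\overline{U'}$. Put $\ell(b):=\sum_\gamma\vartheta(\gamma^{-1}b)|\gamma|$. Then
$$\ell(\gamma b)=|\gamma|+\sum_\delta\vartheta(\delta^{-1}b)\,(|\gamma\delta|-|\gamma|).$$
So $\ell(\gamma b)=|\gamma|+O(1)$ for $b$ in a compact set, and $i\partial\bar\partial\ell$ is bounded with respect to $\omega$ on $\tilde U''$.

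For $a\in Q_1$ choose a cut-off function $\beta_a$ equal to $1$ near $a$ and supported in a small ball about $a$ that projects injectively to $U''$. The radii and derivative bounds can be taken independent of $a$. With $d=\dim B$, consider the weight
$$\psi_a:=C|b|^2-2A\ell+d\log|b-a|^2,$$
where $|b-a|$ is the Euclidean distance between the projections of $b$ and $a$. For large $C$, independent of $a$, the first term absorbs both the Levi form of $2A\ell$ and the Ricci form of $\omega$. Hörmander's estimate on the Stein manifold $\tilde U''$ (see [Dem], Chapter VIII) gives solutions of $\bar\partial w_a=\bar\partial\beta_a$ for which $\int|w_a|^2e^{-\psi_a}\omega^d$ is bounded independently of $a$.

Since $e^{-\psi_a}$ is not integrable near any point of $\Gamma a$, the function $w_a$ vanishes on $\Gamma a$. Thus $f_a:=\beta_a-w_a$ is holomorphic, $f_a(a)=1$, and $f_a(\gamma a)=0$ for $\gamma\ne1$. The integrals $\int|f_a|^2e^{2A\ell}\omega^d$ are uniformly bounded. By the mean value inequality, the functions $f_a$ satisfy (4) on compact subsets of $\tilde U''$.

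The sum $S_a(b):=\sum_\gamma f_a(\gamma b)$ is a holomorphic function on $U''$ with $S_a(a)=1$. Finitely many of these functions, say $S_{a_1},\dots,S_{a_p}$, have no common zero on $\overline{U'}$. Choose $g_k\in\mathcal O(U')$ with $\sum g_kS_{a_k}=1$. Then
$$\chi_a:=f_a+(1-S_a)\sum_kg_kf_{a_k}$$
satisfies (3) and (4). ∎

We now extract the required weights from $E_T$. By (2), the formula
$$\delta^*(\alpha,k):=(\delta^*\alpha+kj(\delta),\,k)$$
defines a right action of $\Gamma$ on $\hat L:=L\oplus\mathbb Z$. Fix a Euclidean norm on $\hat L\otimes\mathbb R$ for which the two summands are orthogonal and $\|(0,1)\|=1$. Put
$$\alpha_\delta:=\delta^*(0,1)=(j(\delta),1).$$
Thus $\|\alpha_\delta\|\ge1$ and $\|\alpha_\delta\|\ge\|j(\delta)\|$. The use of the minimum principle in this setting goes back to [Loeb].

**Lemma 8.** *Assume that $E_T$ is Stein, and let $U'\Subset B$ be open. Then there are continuous plurisubharmonic functions $v_0$ and $v_1\le0$ on $\tilde U'$ such that $v_0\circ\delta$ and $v_1\circ\delta$ depend on $\delta$ only through $j(\delta)$. Moreover, for every compact $Q\subset\tilde U'$, every $R>0$ and all $\delta\in\Gamma$,*
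$$v_0\circ\delta\le C_{Q,R}-R\|\alpha_\delta\|\quad\text{on }Q,\tag{5}$$
$$i\partial\bar\partial(v_1\circ\delta)\ge c_Q\|\alpha_\delta\|\,\omega\quad\text{near }Q,\tag{6}$$
*where $c_Q>0$.*

*Proof of Lemma 8.* Let $\hat E$ be the flat bundle with fiber $\operatorname{Hom}(\hat L,\mathbb C_*)$. Since $\Gamma$ acts trivially on $\hat L/L$, it is a principal $\mathbb C_*$-bundle over $E_T$. Hence it is Stein.

Average a smooth strictly plurisubharmonic exhaustion function of $\hat E$ over the compact tori in the fibers. In the coordinates $x=\log|t|\in\operatorname{Hom}(\hat L,\mathbb R)$ we obtain a smooth function $u(b,x)$ such that $u(b,\operatorname{Re}\zeta)$ is strictly plurisubharmonic and
$$u(\delta b,\delta x)=u(b,x),\qquad\text{where }\langle\delta x,\alpha\rangle=\langle x,\delta^*\alpha\rangle .$$
The function $u$ is convex and proper in $x$, locally uniformly in $b$. Replacing it by $e^u$, we may assume that it grows faster than linearly in $x$.

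The function $u(b,0)$ descends to $B$, so we can choose $M>\sup_{U'}u(b,0)$. Define
$$v_0(b,\alpha):=\min_x\,\big(u(b,x)-\langle x,\alpha\rangle\big),\qquad v_1(b,\alpha):=\min\{-\langle x,\alpha\rangle:\ u(b,x)\le M\}.$$
Both functions are continuous, and they are plurisubharmonic in $b$ by Theorem 5. We have $v_1\le0$ and $v_k(\delta b,\alpha)=v_k(b,\delta^*\alpha)$. Put $v_k(b):=v_k(b,(0,1))$, so that $v_k\circ\delta=v_k(\cdot,\alpha_\delta)$.

Choosing $x$ with $\|x\|=R$ and $\langle x,\alpha_\delta\rangle=R\|\alpha_\delta\|$ gives (5).

To prove (6), take a coordinate ball $\Delta\Subset\tilde U'$ with coordinate $b$. For $\|y\|\le1$ consider
$$u_y(b,\zeta):=u\big(b,\operatorname{Re}\zeta-\varepsilon|b|^2y\big),$$
where for the moment $|b|$ is the norm in this coordinate. Choose a large ball $X$ in the $x$-space and then a small $\varepsilon>0$. By compactness, for all such $y$ the function $u_y$ is plurisubharmonic on $\{b\in\Delta,\ \operatorname{Re}\zeta\in X\}$, and this set contains $\{b\in\Delta,\ u_y<M\}$. So the latter set is pseudoconvex, and its fibers are tubes over convex sets. Apply Theorem 5 to the function $-\langle\operatorname{Re}\zeta,\alpha\rangle$ on it. We find that
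$$v_1(b,\alpha)-\varepsilon|b|^2\langle y,\alpha\rangle$$
is plurisubharmonic on $\Delta$. Choose $y$ with $\langle y,\alpha\rangle=\|\alpha\|$, and cover $Q$ by finitely many such balls. This gives (6). ∎

*Proof of Theorem 1.* Let $\tau$ be a smooth strictly plurisubharmonic exhaustion function on $B$. It suffices to show that $E$ is Stein over each set $\{\tau<c\}$. If $c'>c$ is a regular value, then each component of $\{\tau<c'\}$ is Stein and has a finitely generated fundamental group, and $E_T$ is Stein over it. So we may assume that $\Gamma$ is finitely generated, and we must show that $E|_U$ is Stein for each Stein open set $U\Subset B$.

Choose a Stein open set $U'$ with $U\Subset U'\Subset B$, and an open set $Q\Subset\tilde U'$ whose projection is $U$.

Let $V\subset H^1(D,\mathbb C)$ be the span of the classes $[\theta_\gamma]$. It is finite-dimensional, and it is $\Gamma$-invariant by (2). Choose a basis $[\theta_{\gamma_1}],\dots,[\theta_{\gamma_q}]$. Let $\sigma$ be the linear map from $V$ to the closed holomorphic $1$-forms on $D$ with $\sigma[\theta_{\gamma_k}]=\theta_{\gamma_k}$.

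The norm of $(\gamma^*)^{-1}$ on $V$ grows at most exponentially in $|\gamma|$, and $\gamma^*\theta_{\gamma_k}=\theta_{\gamma_k\gamma}-\theta_\gamma$. So Lemma 6 gives an $A_1\ge A_0$ such that, for every compact $K\subset D$,
$$\sup_K\big|\gamma^*\sigma\big((\gamma^*)^{-1}\alpha\big)\big|\le C_Ke^{A_1|\gamma|}\|\alpha\|,\qquad\alpha\in V,\ \gamma\in\Gamma .$$
Apply Lemma 7 with $Q_0=\overline Q$ and with $A$ so large that $\sum_\gamma e^{(A_1-A)|\gamma|}<\infty$.

Fix $a\in\overline Q$ and write $\chi=\chi_a$. For $b\in\tilde U'$ and $\alpha\in V$ define closed holomorphic $1$-forms on $D$ by
$$\sigma_b\alpha:=\sum_\gamma\chi(\gamma b)\,\gamma^*\sigma\big((\gamma^*)^{-1}\alpha\big),\qquad\Theta_b:=\sum_\gamma\chi(\gamma b)\,\theta_\gamma .$$
By (4) the series converge locally uniformly on $\tilde U'\times D$. The sums are holomorphic in $b$, and they are bounded on compact sets independently of $a$ (for $\|\alpha\|\le1$). We have $[\Theta_b]\in V$, and (3) gives $[\sigma_b\alpha]=\alpha$. Replacing $\gamma$ by $\gamma\delta$ in the series and using (2) and (3), we get
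$$\delta^*(\sigma_{\delta b}\alpha)=\sigma_b(\delta^*\alpha),\qquad\delta^*\Theta_{\delta b}=\Theta_b-\theta_\delta .$$
Consequently the form
$$\eta_b:=\Theta_b-\sigma_b[\Theta_b]$$
is exact and satisfies
$$\delta^*\eta_{\delta b}=\eta_b-\theta_\delta+\sigma_b[\theta_\delta].\tag{7}$$

Put
$$\Phi_a(b,z):=\varphi(z)-2\operatorname{Re}\int_{z_0}^z\eta_b .$$
Since $2\operatorname{Re}\int_{z'}^z\theta_\delta=h_\delta(z)-h_\delta(z')$, formulas (1) and (7) give
$$\Phi_a(\delta b,\delta z)-\Phi_a(\delta b,\delta z')=\Phi_a(b,z)-\Phi_a(b,z')-2\operatorname{Re}\int_{z'}^z\sigma_b[\theta_\delta].\tag{8}$$
The last term does not depend on the path, because the periods of $\sigma_b[\theta_\delta]$ are purely imaginary. The point of (8) is that the Jacobian $J_\delta$ has disappeared and only its cohomology class is left.

To control the additive constant, which depends on $b$, we put
$$\Psi_a(b,z):=\sum_\gamma\vartheta(\gamma^{-1}b)\,\big(\Phi_a(b,z)-\Phi_a(b,\gamma z_0)\big).$$
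Evaluate this at $(\delta b,\delta z)$, replace $\gamma$ by $\delta\gamma$, and use (8) with $z'=\gamma z_0$. The result is
$$\Psi_a(\delta b,\delta z)=\varphi(z)-H_{a,\delta}(b,z)+\kappa_{a,\delta}(b),\tag{9}$$
where
$$H_{a,\delta}(b,z):=2\operatorname{Re}\int_{z_0}^z\big(\eta_b+\sigma_b[\theta_\delta]\big),\qquad\kappa_{a,\delta}(b):=\sum_\gamma\vartheta(\gamma^{-1}b)\big(H_{a,\delta}(b,\gamma z_0)-\varphi(\gamma z_0)\big).$$

The function $H_{a,\delta}$ is pluriharmonic in $(b,z)$ and depends on $\delta$ only through $j(\delta)$. On every compact subset of $\tilde U'\times D$ it is bounded, together with its first and second derivatives, by a constant times $\|\alpha_\delta\|$. The constant does not depend on $a$ or $\delta$. Near $\overline Q$ the sum defining $\kappa_{a,\delta}$ involves a fixed finite set of $\gamma$. Hence there are constants, independent of $a$ and $\delta$, such that
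$$\Psi_a(\delta b,\delta z)\le C_K\|\alpha_\delta\|\quad\text{on }Q\times K,\ \ K\subset D\text{ compact},\tag{10}$$
$$i\partial\bar\partial\,[\Psi_a(\delta b,\delta z)]\ge i\partial\bar\partial\varphi-C_0\|\alpha_\delta\|\,\omega\quad\text{on }Q\times D.\tag{11}$$

Take $v_0$ and $v_1$ from Lemma 8, and put $v:=v_0+Nv_1$, where $Nc_{\overline Q}\ge C_0+1$. Define on $\tilde U\times D$
$$G(b,z):=\sup\big\{\Psi_a(\delta b,\delta z)+v(\delta b):\ a\in\overline Q,\ \delta\in\Gamma\big\}.$$
This function is $\Gamma$-invariant, so it is enough to study it on $Q\times D$.

For $b\in Q$ take $a=b$ and $\delta=1$. By (3) we have $\Theta_b=\theta_1=0$, hence $\eta_b=0$ and $\Phi_b(b,\cdot)=\varphi$. Since $v$ is bounded on $\overline Q$, it follows that
$$G(b,z)\ge\varphi(z)-C\quad\text{on }Q\times D.\tag{12}$$

By (5) with $R=C_K+1$ and by (10), the term with index $(a,\delta)$ is at most $C'_K-\|\alpha_\delta\|$ on $Q\times K$. Thus $G$ is finite. In view of (12), only those $\delta$ for which $\|\alpha_\delta\|$ stays below a fixed bound matter on $Q\times K$. They give finitely many values of $j(\delta)$, and the corresponding terms form an equicontinuous family by (9). So $G$ is continuous.

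By (6) and (11), every term has Levi form at least $i\partial\bar\partial\varphi+\omega$ on $Q\times D$. Therefore $G-\varphi-|b|^2$ is plurisubharmonic there.

Hence $G$ defines a continuous strictly plurisubharmonic function on $E|_U$. Add to it a plurisubharmonic exhaustion function of $U$. By (12) the sum exhausts $E|_U$, so $E|_U$ is Stein. ∎

*Proof of Corollary 2.* (a) By Kronecker's theorem all the eigenvalues are roots of unity. Let $\Gamma_1\subset\Gamma$ be the subgroup of finite index that acts trivially on $L/3L$. If $\mu$ is an eigenvalue of an element of $\Gamma_1$, then $(\mu-1)/3$ is an algebraic integer whose conjugates all have modulus less than one. So $\mu=1$, and $\Gamma_1$ acts by unipotent matrices.

By Kolchin's theorem, $L$ has a $\Gamma_1$-invariant filtration with quotients $\mathbb Z$ on which $\Gamma_1$ acts trivially. The pull-back of $E_T$ to the finite covering $\tilde B/\Gamma_1$ is therefore a tower of principal $\mathbb C_*$-bundles over a Stein manifold. Hence $E_T$ is Stein, and Theorem 1 applies.

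(b) This follows from (a), since $L$ has rank at most one.

(c) We may assume $L\ne0$. Write $B=\{|\operatorname{Im}w|<W\}/\mathbb Z$ with $W=m/4\pi$, and let $\gamma$ be the generator $w\mapsto w+1$. The hypothesis says that $\log r\le\pi/2W$. For $\kappa>\pi/2W$ consider
$$\sum_{k\in\mathbb Z}\sum_\alpha\big|e^{-\cosh\kappa(w+k)}\,(\gamma^kt)(\alpha)\big|^2,$$
where $\alpha$ runs through a basis of $L$ and its negatives.

Choose $r_1$ with $r<r_1<e^\kappa$. On compact subsets of $T$ we have $\log|(\gamma^kt)(\alpha)|\le Cr_1^{|k|}$. So the series converges locally uniformly for $|\operatorname{Im}w|<\pi/2\kappa$. Its sum is invariant and plurisubharmonic, and on the fibers it is strictly plurisubharmonic and proper, locally uniformly in $w$. Adding a strictly plurisubharmonic exhaustion function of the base, we see that $E_T$ is Stein over $\{|\operatorname{Im}w|<\pi/2\kappa\}/\mathbb Z$. Letting $\kappa$ decrease to $\pi/2W$ shows that $E_T$ is Stein.

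(d) As in the proof of Theorem 1, we may assume that $\Gamma$ is finitely generated. By (2), $j$ is now a homomorphism, so $L:=j(\Gamma)$ is finitely generated. For this $L$ we have $E_T=B\times T$, and the proof of Theorem 1 applies.

The last assertion follows from (a), because the matrices have determinant $\pm1$. ∎

It remains to prove Theorem 3. The Cœuré–Loeb domain covers a punctured cusp singularity, a connection exploited in [Zaf 1] and [Kus-Ohs]. We shall kill its fundamental group by attaching handles to the quotient. For this we need two known theorems. The first is a construction carried out near the boundary.

**Theorem 9** (see [Eli], [Gom], and [Cie-Eli], Chapter 8). *Let $W$ be a compact complex surface with boundary, and let $\varrho$ be a continuous function on $W$ that attains its maximum exactly on $\partial W$. Assume that on a collar $N$ of $\partial W$ the function $\varrho$ is smooth, strictly plurisubharmonic and without critical points. Given finitely many loops in $\partial W$, one can attach $2$-handles along disjoint knots freely homotopic to them so that the resulting manifold $W'$ carries a complex structure and a function $\varrho'$ with the following properties:*

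- *both agree with the old ones near the closure of $W\setminus N$;*
- *$\varrho'$ is smooth and strictly plurisubharmonic on $N$ and on the handles;*
- *$\partial W'$ is a regular level set of $\varrho'$, and $\varrho'$ attains its maximum exactly there.*

**Theorem 10** (see [Col-Die]). *Let $Z$ be a Stein space with isolated singularities, and let $\pi:X\to Z$ be an unbranched Riemann domain. If every point of $Z$ has a neighborhood with Stein preimage, then $X$ is Stein.*

*Proof of Theorem 3.* Let $g(z):=(z_1^2z_2,\,z_1z_2)$. Let $e_+,e_-$ be eigenvectors of its matrix, with eigenvalues $\lambda>1$ and $1/\lambda$. For $c\ge0$ put
$$D_c:=\{z\in\mathbb C_*^2:\ (\log|z_1|,\log|z_2|)=te_++se_-,\ t>0,\ ts>c\}.$$
These are $g$-invariant pseudoconvex Reinhardt domains. The flat bundle over $\mathbb C_*$ with fiber $D_c$ and monodromy $g$ is not Stein. For $c=0$ this is [Coe-Loeb], and in general it is the hyperbolic case in the proof of Theorem 1 of [Pfl-Zwo].

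The quotient $D_0/\langle g\rangle$ can be completed at the end $ts\to\infty$ by a cycle $\mathcal C$ of rational curves, which contracts to a normal singular point (see [Hirz]). The function $\varrho:=1/(ts)$, extended by zero on $\mathcal C$, is continuous. It is strictly plurisubharmonic off $\mathcal C$, because $-\log t-\log s$ is strictly convex.

Let $W:=\{\varrho\le1\}$. The set $W\setminus\mathcal C$ retracts onto $\partial W$, which is a torus bundle over the circle with fundamental group $\mathbb Z^2\rtimes\mathbb Z$. Apply Theorem 9, with a collar inside $\{\varrho>1/2\}$, to two loops generating $\mathbb Z^2$. Then $\pi_1(W'\setminus\mathcal C)=\mathbb Z$.

The interior of $W'$ is strongly pseudoconvex. Since $\varrho'$ is strictly plurisubharmonic off $\mathcal C$, all its compact curves lie in $\mathcal C$. Contracting $\mathcal C$ gives a normal Stein surface with one singular point $p$. In this surface let $Z:=\{\varrho'<c\}$, with $c$ slightly smaller than $\max\varrho'$. Then $Z$ is a relatively compact Stein open set and $\pi_1(Z\setminus\{p\})=\mathbb Z$.

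Let $F$ be the universal covering of $Z\setminus\{p\}$. As $Z\setminus\{p\}$ is relatively compact in a Stein space, it is Kobayashi hyperbolic, and hence so is $F$. The preimage in $F$ of the neighborhood $\{\varrho<1/2\}$ of $p$ is the covering associated with the subgroup $\mathbb Z^2$, that is, the Stein domain $D_2$. Every other point of $Z$ has an evenly covered Stein neighborhood. By Theorem 10, $F$ is Stein.

A generator of the deck group of $F$ restricts to $g$ on $D_2$. Let $E$ be the flat bundle over $\mathbb C_*$ with fiber $F$ and this monodromy. The bundle $E'$ with fiber $D_2$ and monodromy $g$ is an open subset of $E$. It is locally Stein in $E$, since over a small disc $\Delta$ it equals $\Delta\times D_2$. If $E$ were Stein, then $E'$ would be Stein by the theorem of Docquier and Grauert (see [Doc-Gra]). This is a contradiction. ∎

**Remark 11.** Boundedness entered the proof of Theorem 1 through flatness and through the function $\varphi$. This function exhausts $D$ and changes under automorphisms by a pluriharmonic term, which is what gives Lemma 6. Theorem 3 shows that hyperbolicity alone is no substitute.

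Theorem 1 is a sufficient condition, and we do not claim its converse in general. Over annuli the converse holds for the Reinhardt domains treated in [Zaf 2]. For which other bounded domains does it hold? Is there an analogue of Theorem 1 when the classes $j(\gamma)$ span a space of infinite dimension?
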